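# Every positive integer is the number of groups of some order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let gnu(n) be the number of isomorphism classes of groups of order n. We prove the conjecture that gnu takes every positive integer value. We construct orders n for which gnu(n) is an explicit additive expression in freely chosen primes, and we solve the resulting Goldbach-type problem with explicit constants.

## 1. Introduction

It is a standing conjecture that the group enumeration function gnu is surjective. It is discussed by Blackburn, Neumann and Venkataraman [2, §21.6], and it is the "gnu-hunting conjecture" of Conway, Dietrich and O'Brien [3]. It is still listed as open in the 2026 account [9].

The best previous result is a finite verification. R. K. Dennis showed that every positive integer below 10⁷ equals gnu(n) for some square-free n, where Hölder's formula applies (see [2, 3, 9]). The equation gnu(n) = N has been studied in detail for N ≤ 7, by Miller and by Mahmoud [11]. Exact formulas are known for other families, such as orders pᵏq with k ≤ 5 [6] and cube-free orders [4]. I know of no earlier proof of the conjecture even for all sufficiently large N.

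**Theorem.** *For every integer N ≥ 10⁷ there is an odd integer n = q⁴r⁴m with gnu(n) = N. Here q and r are primes, and m is a product of at most eight further distinct primes. Together with Dennis's verification, this shows that every positive integer is a value of gnu.*

The stronger conjecture that square-free orders always suffice is not addressed here.

**Method.** We use the key idea of Dietrich and Wilson [5, §4]. Congruence conditions on n force the Sylow subgroups for the large primes to be normal, and a coprime extension by a cyclic group is then determined by the image of the action. They apply this to typical orders in order to test isomorphism. We instead design orders for which the possible images can be counted, and we reprove the facts we need from [5].

Independent actions make group counts multiply. We arrange that the actions which contribute large numbers of groups exclude one another, so that their counts add (Section 2). Section 3 treats 10⁷ ≤ N ≤ 5·10²⁴ by a greedy argument. Section 4 treats larger N by the circle method.

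**Quoted inputs.** Besides Dennis's verification and the estimates stated in Section 4, we use the following. As usual, θ(x;k,a) is the sum of log p over primes p ≤ x with p ≡ a (mod k). We assume (a,k) = 1.

**(P1)** For 3 ≤ k ≤ 10⁴ and x ≥ 8·10⁹, we have |θ(x;k,a) − x/φ(k)| < x/(840 log x) [1, Theorem 1.2]. For k = 64 and 1 ≤ x ≤ 10¹⁰, the same difference is at most 2.072√x [14, Theorem 2].

**(P2)** Inside [10⁶, 9·10¹⁴], every interval of length 30000 contains a prime ≡ 1 (mod 4), and every interval of length 400000 contains a prime ≡ 1 (mod 12).

Indeed, below 10¹⁵ the gaps between twin prime pairs are at most 23382, and the gaps between prime triplets (p, p+4, p+6) are at most 386574 [10, Tables 2 and 3.2]. Each pair contains a prime ≡ 1 (mod 4), and each triplet contains a prime ≡ 1 (mod 12).

**(P3)** Every even number in [10⁵, 10⁶] is an unordered sum of two primes in more than 45 ways.

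These counts have been computed far beyond this range [15]. The last tabulated even number with at most 45 representations is 4412 [13].

The finite computations behind these inputs are quoted and have not been repeated. No new machine computation is used.

## 2. Counting the groups

Call two primes p, p′ *linked* if p = p′, or p | p′−1, or p′ | p−1. Fix a pairwise unlinked family of primes, all at least 7, with product m. Each member is given a *type*.

- One member, d, satisfies d ≡ 3 (mod 4) and has type (2,0).
- Every other member p has a type (i,j) ∈ {0,3,4}², and p ≡ 1 modulo each nonzero entry of its type.

By the Chinese remainder theorem and Dirichlet's theorem, we can choose primes q > m and r > q⁴ with the following properties.

- If p has type (i,j), then q has order i and r has order j modulo p. An entry 0 means that the residue is a primitive root, so its order is at least 6.
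- If p has type (3,3) or (4,4), then r ≡ q (mod p).
- The prime r is a primitive root modulo q.

Put n = q⁴r⁴m and

$$T=(d+81)/4.$$

**Lemma 1.** *gnu(n) is the number of triples (Q, R, [C]), where Q and R are isomorphism types of groups of orders q⁴ and r⁴, and [C] is a conjugacy class of cyclic subgroups of Aut Q × Aut R of order dividing m.*

*Proof.* A group G of odd order n is soluble by the Feit–Thompson theorem, so it has a Sylow basis. Let Q and R be the members of the basis for q and r.

No prime power greater than 1 dividing n/q⁴ is ≡ 1 (mod q). By Sylow's theorem, Q is normal in QP for every other member P of the basis. Hence Q is normal in G, and likewise R is normal. By Schur–Zassenhaus, Q × R has a complement, unique up to conjugacy. It is cyclic because gcd(m, φ(m)) = 1. Thus G = (Q × R) ⋊ Cₘ.

An isomorphism between two such groups preserves Q and R. After composition with an inner automorphism it also preserves the complements, so it conjugates the image of one action to the image of the other.

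Conversely, if the images are conjugate we may assume that they are equal. Two surjections from Cₘ onto the same group differ by an automorphism of Cₘ, as one checks prime by prime. So the two groups are isomorphic. ∎

**Lemma 2.** *A prime divisor of m/d can divide |Aut Q| only if Q is elementary abelian. The same holds for R, and d never divides |Aut R|. There are exactly T pairs (Q,[C]) with C ≤ Aut Q of order dividing d.*

*Proof.* The kernel of Aut Q → GL(Q/Φ(Q)) is a q-group. The corresponding fact for R shows that d ∤ |Aut R|, since r has order greater than 4 modulo d.

We use the classical list of the 15 groups of order q⁴. Let E and E′ be the nonabelian groups of order q³, of exponents q and q² respectively.

For the following ten groups, Q/Φ(Q) has a complete flag invariant under Aut Q:

- the cyclic group, and $C_{q^3}\times C_q$;
- the three 2-generator groups of class 2, whose abelianization is $C_{q^2}\times C_q$;
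- the four groups of class 3, in which $C_Q([Q,Q])$ is a characteristic maximal subgroup;
- $E'\times C_q$, where the images of Z(Q) and Ω₁(Q) form the flag.

Since m is coprime to q(q−1), it is coprime to |Aut Q| for these groups.

Four more groups are $C_{q^2}^2$, $C_{q^2}\times C_q^2$, $E\times C_q$ and $E\circ C_{q^2}$. In each, Q/Φ(Q) has an invariant series with one factor of dimension 2 and at most one other factor, of dimension 1. The group induced on the 2-dimensional factor contains SL₂(q). So d is the only prime divisor of m that divides |Aut Q|, and the Sylow d-subgroup is cyclic and nontrivial. Each of these groups therefore has one class of subgroups of order d.

The remaining group is elementary abelian. The same case distinction applies to R, which proves the first two assertions.

An element of order d in GL₄(q) is determined up to conjugacy by its eigenvalues $\zeta^{\pm s},\zeta^{\pm t}$. Here ζ is a fixed primitive d-th root of unity and (s,t) is any nonzero vector of $\mathbb F_d^2$. So the classes of subgroups of order d correspond to the orbits on $\mathbb P^1(\mathbb F_d)$ of the group

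$$\{\lambda\mapsto\lambda,\ \ \lambda\mapsto-\lambda,\ \ \lambda\mapsto1/\lambda,\ \ \lambda\mapsto-1/\lambda\}.$$

As d ≡ 3 (mod 4), these maps fix d+1, 2, 2 and 0 points. There are therefore (d+5)/4 orbits. Including the trivial subgroups, the total is 15 + 4 + (d+5)/4 = T. ∎

**Proposition 3.** *Suppose the family consists of d, of primes a, b, c of types (3,3), (3,4), (4,3) respectively, and of one of the following:*

- *(A) one prime u of type (4,4);*
- *(B) two primes u, v of type (4,4);*
- *(C) two primes of type (4,0) and two of type (0,4).*

*In case (A),*

$$\operatorname{gnu}(n)=21T+165+8\Big(\frac{a-1}{6}+\frac{b-1}{24}+\frac{c-1}{12}+\frac{u-1}{4}\Big).\tag{1}$$

*In cases (B) and (C),*

$$\operatorname{gnu}(n)=25T+323+\tfrac43(a+c-2)+\tfrac23(b-1)+U,\tag{2}$$

*where U = 2(u+2)(v+2) in case (B) and U = 74 in case (C).*

*Proof.* Let p | m, and suppose q has order i ∈ {3,4} modulo p. The Sylow p-subgroup of GL₄(q) is cyclic, so all subgroups of order p are conjugate. An element of order p has four distinct eigenvalues. Its centralizer is a torus, namely $\mathbb F_{q^3}^\times\times\mathbb F_q^\times$ if i = 3 and $\mathbb F_{q^4}^\times$ if i = 4.

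Fix one such torus for each i. Let $K_i$ be its subgroup whose order is the product of the primes whose type has first entry i. Apart from those primes, the order of the torus is divisible by no prime factor of m if i = 3, and only by d if i = 4.

By comparing eigenvalues, we see that an element normalizing a nontrivial subgroup of $K_i$ is a torus element times a power of the Frobenius map. It therefore acts on $K_i$ as a power of x ↦ x^q, and all these powers occur. Define $K'_j\le \mathrm{GL}_4(r)$ in the same way, and put $K_0=K_0'=1$.

Take a triple (Q,R,[C]). Write $C=C_d\times C'$, where $|C_d|$ divides d and |C′| divides m/d. The projections of C are abelian. By Lemma 2 and the above, there is a unique pair (i,j) ∈ {0,3,4}² such that C′ is conjugate to a subgroup of $K_i\times K_j'$ that projects nontrivially to each factor with nonzero index.

Let $W^*_{ij}$ be the number of such cyclic subgroups, modulo the two Frobenius maps. For each of them, the remaining data can be chosen as follows.

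- If i = 0, there are T choices of $(Q,[C_d])$.
- If i = 3, then Q is elementary abelian and $C_d=1$.
- If i = 4, then Q is elementary abelian, and $C_d$ is trivial or is the unique subgroup of order d in the torus. This gives two choices.
- There are 15 choices of R if j = 0, and one otherwise.

Let $W_{ij}$ count all cyclic subgroups of $K_i\times K'_j$ modulo the Frobenius maps. Then $W_{ij}=\sum W^*_{i'j'}$, summed over i′ ∈ {0,i} and j′ ∈ {0,j}. Inclusion–exclusion gives

$$\operatorname{gnu}(n)=(T-3,\ 1,\ 2)\;W\;(13,\ 1,\ 1)^{\mathsf T},\tag{3}$$

where the rows and columns of W are indexed by 0, 3, 4.

A cyclic subgroup is chosen one prime at a time. A prime dividing exactly one of $|K_i|$ and $|K_j'|$ contributes a factor 2 to $W_{ij}$.

A prime p of type (i,j), with i and j nonzero, offers p+2 subgroups of $\mathbb F_p^2$. These are zero, the two axes, and p−1 lines with slopes in $\mathbb F_p^\times$. The Frobenius maps fix the first three and multiply the slopes by q⁻¹ and r. So a single such prime contributes

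$$Y_{ij}=3+\frac{p-1}{\operatorname{lcm}(i,j)}.$$

In case (B) we have r ≡ q (mod uv), so the Frobenius maps act on the (u+2)(v+2) choices through a group of order 4. This group fixes nine choices and acts freely on the others. So in case (B) we put

$$Y_{44}=9+\frac{(u+2)(v+2)-9}{4}.$$

In case (C) we have $W_{44}=2^6$, and we put $Y_{44}=16$. In both cases $8Y_{44}=U+54$.

The matrix W is therefore

$$\begin{pmatrix}1&4&4\\4&4Y_{33}&4Y_{34}\\4&4Y_{43}&4Y_{44}\end{pmatrix}\text{ in case (A)},\qquad
\begin{pmatrix}1&4&8\\4&4Y_{33}&8Y_{34}\\8&8Y_{43}&4Y_{44}\end{pmatrix}\text{ in cases (B), (C)}.$$

Substituting in (3) gives (1) and (2). ∎

## 3. The range 10⁷ ≤ N ≤ 5·10²⁴

**Lemma 4.** *Let s and p < p′ be odd primes with p² > s, p′ < 2p and p′ − p < s. Then p and p′ are not both linked to s.*

*Proof.* An odd prime linked to s either divides s−1 and is less than s/2, or equals s, or is ≡ 1 (mod s) and exceeds 2s. Since p′ < 2p, both primes would fall in the same case. This gives pp′ | s−1, or p = p′, or s | p′−p. All three are impossible. ∎

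We choose the terms of (2) in turn.

**Step 1: the term U.** If N < 10¹⁴, use case (C), so that U = 74. In that case, ignore all references to u and v below.

If N ≥ 10¹⁴, use case (B). Put F = max(2·10⁶, N/(1.8·10¹⁵)). By (P2) there is a prime v ≡ 1 (mod 4) in (F, F+30000], and v+2 < 2.8·10⁹. The number

$$u_0=\frac{N-10^8}{2(v+2)}-2$$

lies between 2·10⁷ and 9·10¹⁴. By (P2), the interval (u₀−60000, u₀] contains two primes ≡ 1 (mod 4). By Lemma 4, one of them is not linked to v; call it u. Then

$$N-U=10^8+2(v+2)(u_0-u)\in[10^8,\ 4\cdot10^{14}].$$

**Step 2: the prime b.** We require

$$V:=N-U-323-\tfrac23(b-1)\in[4\cdot10^5,\ 1.2\cdot10^6].$$

This confines b to an interval of length 1.2·10⁶ inside (10⁷, 6·10¹⁴). By (P2), the interval contains three primes ≡ 1 (mod 12).

In case (B) these primes exceed 10⁸, while 2·10⁶ < u, v < 10¹⁵. By Lemma 4, at most one of them is linked to u and at most one to v. Choose b linked to neither.

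**Step 3: the prime d.** We require d ≡ 3 (mod 4) and 25T ≡ V−8 (mod 16). These conditions specify one reduced residue class modulo 64. By (P1), the logarithms of the primes of that class in (10⁴, 4·10⁴] have sum at least

$$30000/32-2.072\cdot300>315.$$

Since (b−1)(u−1)(v−1) < 2·10³⁹, one of these primes does not divide that product. Take it as d. It is smaller than b, u and v, so it is linked to none of them.

**Step 4: the primes a and c.** Define k by (4/3)(k−2) = V − 25T. By Step 3, k is an integer with k ≡ 8 (mod 12). As 63000 < 25T < 251000, we have 10⁵ < k < 10⁶.

Discard the representation k = 3 + (k−3), if it occurs. In every other representation of k as a sum of two primes, one summand a is ≡ 7 (mod 12) and the other summand c is ≡ 1 (mod 12). Also discard every representation with a summand of one of the following kinds.

- The summand equals d. There is one such value.
- The summand is ≡ 1 (mod d), and hence ≡ 1 (mod 6d). There are at most 16 such primes below 10⁶.
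- The summand divides (k−1)(d−1)(b−1)(u−1)(v−1). This number is less than 10⁵⁰. A product of 28 distinct primes ≡ 1 (mod 6) exceeds 6²⁸·28! > 10⁵¹, so there are at most 27 such values.

We have discarded at most 1+1+16+27 = 45 representations. By (P3), one remains. Its summands are not linked to d, b, u or v, since b, u and v exceed 10⁶. They are not linked to each other, because a | c−1 would imply a | k−1, and similarly with a and c exchanged.

In case (C), finally add four primes ≡ 1 (mod 4), one at a time. Choose each to be larger than all the earlier primes and ≡ 2 modulo each of them.

The family is pairwise unlinked and satisfies the congruences required by its types. By (2), gnu(n) = N. ∎

## 4. The range N ≥ 5·10²⁴

**Proposition 5.** *Let M ≥ 5·10²³ be an integer, and let d be a prime with √M < d ≤ M. There are positive integers $x_4,x_6,x_{12},x_{24}$ with sum M such that the four numbers $kx_k+1$ are primes ≥ 7, and these primes and d are pairwise unlinked.*

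This completes the proof of the Theorem. Indeed, the conditions d ≡ 3 (mod 4) and 21T ≡ N−165 (mod 8) specify a reduced class modulo 32. By (P1), that class contains a prime d in (√N, 2√N]. The integer M = (N−165−21T)/8 lies between N/9 and N/8. Apply Proposition 5, and use (1) with

$$a=6x_6+1,\quad b=24x_{24}+1,\quad c=12x_{12}+1,\quad u=4x_4+1.$$

The rest of this section proves Proposition 5. The letters a, b, n, q, R are now free for other uses. We write e(t) = exp(2πit), ‖t‖ for the distance from t to ℤ, and O\*(E) for a quantity of modulus at most E. Put

$$y=M/20,\qquad \ell=\log(24M),\qquad r_0=150000,$$

$$h_X(\xi)=\min_{q\ge1}\max\big(q,\ X\|q\xi\|/8\big).$$

### 4.1. Pointwise estimates

Let η₂(t) = 4 max(log 2 − |log 2t|, 0). This is the density of a product of two independent uniform variables on [1/2,1]. Put

$$\kappa(w)=\sqrt{2/\pi}\,w^2e^{-w^2/2},\qquad \eta(t)=\int_0^\infty\eta_2(t/w)\kappa(w)\,\frac{dw}{w}.$$

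Then η is a probability density on (0,∞), with mean (9/8)√(2/π) < 0.9. Its total variation is at most four times that of κ, and hence less than 5. So η ≤ 2.5, and the transform $\hat\eta(\delta)=\int\eta(t)e(\delta t)\,dt$ satisfies $|\hat\eta(\delta)|\le\min(1,1/|\delta|)$. Define

$$S_X(\xi)=\frac1X\sum_n\Lambda(n)\eta(n/X)e(n\xi),\qquad \Sigma(\xi,Y)=\sum_n\Lambda(n)\eta_2(n/Y)e(n\xi).$$

We quote two results from Helfgott's proof of the ternary Goldbach conjecture.

**(H1)** [7, Corollary 1.3, with the weight normalized.] Let X ≥ 10⁸, let χ be primitive modulo q ≤ 300000, and let |δ| ≤ 1.2·10⁶/q. Then

$$\frac1X\sum_n\Lambda(n)\chi(n)\eta(n/X)e(\delta n/X)=1_{q=1}\hat\eta(\delta)+O^*\Big(\frac{4.269\cdot10^{-14}}q+\frac{380600q^{-1/2}+76}{\sqrt X}\Big).$$

**(H2)** [8, Main Theorem, with L rounded up.] Let Y ≥ Y₀ = 2.16·10²⁰ and Q = (3/4)Y^{2/3}. Write 2ξ = a/q + δ/Y with (a,q) = 1, q ≤ Q and |δ|/Y ≤ 1/(qQ). Put t = q·max(2, |δ|/4).

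If q > Y^{1/3}/6, then |Σ(ξ,Y)| ≤ Y·B(Y), where

$$B(Y)=0.2727\,Y^{-1/6}(\log Y)^{3/2}+1218\,Y^{-1/3}\log Y.$$

If q ≤ Y^{1/3}/6, then

$$\frac{|\Sigma(\xi,Y)|}{Y}\le\frac{(R_{Y,t}\log t+0.5)\sqrt{q/\varphi(q)}+2.5}{\sqrt t}+\frac{2L}{t}+3.2\,Y^{-1/6},$$

where

$$R_{Y,t}=0.27125\log\Big(1+\frac{\log4t}{2\log(9Y^{1/3}/(2.004t))}\Big)+0.41415,$$

$$L=\frac q{\varphi(q)}(3.25\log t+9)+9\log t+23.$$

We also use three bounds from Rosser and Schoenfeld [16]:

- $\sum_{n\le x}\Lambda(n)<1.04x$;
- $q/\varphi(q)<z(q):=e^\gamma\log\log q+2.51/\log\log q$ for q ≥ 3;
- $P(R):=\prod_{p\le R}p/(p-1)\le1.8\log R$ for R ≥ r₀.

**Lemma 6.** *Let X ≥ 10²³.*

*(i) If (a,q) = 1, q ≤ 300000 and |δ| ≤ 1.2·10⁶/q, then*

$$S_X(a/q+\delta/X)=\frac{\mu(q)}{\varphi(q)}\hat\eta(\delta)+O^*(10^{-5}).$$

*(ii) If $h=h_X(2\xi)\ge r_0$, then*

$$|S_X(\xi)|\le1.14\max\big(0.056(r_0/h)^{3/8},\ B(X)\big).$$

*Proof.* (i) For (n,q) = 1 we have $e(an/q)=\varphi(q)^{-1}\sum_\chi\tau(\bar\chi)\chi(an)$. The Gauss sum equals μ(q) for the principal character, and has modulus at most √q\* for a character of conductor q\*. Applying (H1) to the inducing primitive characters gives the main term, with an error of at most

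$$10^{-13}+(380600+76\cdot548)/\sqrt X<2\cdot10^{-6}.$$

Powers of primes dividing q contribute less than 10⁻¹⁰.

(ii) In the second case of (H2) we have t ≤ Y^{1/3}/3. Hence 3.2Y^{−1/6} ≤ 2/√t, and

$$R_{Y,t}\le\rho(t):=0.27125\log\big(1+(\log4t)/5.2\big)+0.41415.$$

Let t₀ = 2r₀. For t ≥ t₀ we have q/φ(q) ≤ z(t), so the bound in (H2) is at most

$$g(t)=\frac{(\rho(t)\log t+0.5)\sqrt{z(t)}+4.5}{\sqrt t}+\frac{2\big(z(t)(3.25\log t+9)+9\log t+23\big)}t.$$

At t₀ we have log t₀ < 12.612, ρ(t₀) < 0.769 and z(t₀) < 5.51. These give g(t₀) < 0.056.

For t ≥ t₀, the logarithmic derivatives of log t, ρ and z with respect to log t are at most 0.08, 0.019 and 0.032. Both numerators in g therefore have logarithmic derivative less than 1/8. Hence g(t) ≤ 0.056(t₀/t)^{3/8}.

For t ≤ t₀, use z(t₀) in place of z(t). The resulting bound, multiplied by t, is increasing in t. So in all cases the bound is at most

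$$\tilde g(t)=0.056\max\big((t_0/t)^{3/8},\ t_0/t\big).$$

Dirichlet's approximation theorem supplies the fraction required in (H2), and t ≥ 2h_Y(2ξ). Therefore

$$|\Sigma(\xi,Y)|\le Y\max\big(\tilde g(2h_Y(2\xi)),\ B(Y)\big)\qquad(Y\ge Y_0).$$

Put $\Gamma=\max(\tilde g(2h),B(X))$. We have $h_{wX}(2\xi)\ge\min(1,w)h$. The functions $\tilde g$ and B decrease, while $t\tilde g(t)$ and YB(Y) are nondecreasing. So for wX ≥ Y₀,

$$|\Sigma(\xi,wX)|\le\max(1,w)X\Gamma.$$

This also holds for wX < Y₀, since then |Σ(ξ,wX)| ≤ 3Y₀ < XB(X). Finally, $S_X(\xi)=X^{-1}\int_0^\infty\Sigma(\xi,wX)\kappa(w)\,dw/w$, so

$$|S_X(\xi)|\le\Gamma\int_0^\infty\max(1,1/w)\kappa(w)\,dw\le\Gamma\big(1+\tfrac16\sqrt{2/\pi}\big)<1.14\,\Gamma.\qquad∎$$

### 4.2. Generating functions and a mean square bound

For k = 4, 6 we have ky ≥ 10²³. Put

$$F_k(\alpha)=\frac2{ky}\sum_{x\ge1}\Lambda(kx+1)\,\eta\Big(\frac{kx+1}{ky}\Big)e(x\alpha)=\frac2k\sum_{j=0}^{k-1}e(-\xi_j)S_{ky}(\xi_j),\tag{4}$$

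where $\xi_j=(\alpha+j)/k$.

For k = 12, 24, let $\nu_k$ be the measure with mass (log p)/(3M) at (p−1)/k, for each prime p ≡ 1 (mod k) with √M < p ≤ kM. Since k/φ(k) = 3 and log(kM) > 57, (P1) gives

$$|\nu_k([0,t])-t/M|\le2\cdot10^{-4}\qquad(0\le t\le M).\tag{5}$$

Put $G_k(\alpha)=\sum_x\nu_k(x)e(x\alpha)$ and $G=G_{12}G_{24}$. Then |G| ≤ 1.001, and Parseval's identity gives

$$\int_0^1|G_k|^2\le\frac{1.0002\,\ell}{3M}.\tag{6}$$

We will show that

$$I:=\int_0^1F_4(\alpha)F_6(\alpha)G(\alpha)e(-M\alpha)\,d\alpha\ \ge\ \frac{0.2}M.\tag{7}$$

Let $\mathfrak A(R)=\{\alpha\in\mathbb R/\mathbb Z:h_y(\alpha)\le R\}$. The next lemma follows the local mean square argument in Tao [17, §4].

**Lemma 7.** *For R ≥ r₀,*

$$\int_{\mathfrak A(R)}|G|\le\frac{1.0002\,(5.6\log R+9.4)}{3M}.$$

*Proof.* By Cauchy–Schwarz it suffices to prove the bound for $|G_k|^2$. Put Z = √y/(5R), so that

$$\ell=2\log Z+2\log R+\log12000.$$

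If log Z ≤ P(R), then ℓ ≤ 5.6 log R + 9.4, and (6) suffices. So suppose log Z > P(R).

Let s range over the square-free integers at most Z that have no prime factor at most R. The support of $\nu_k$ omits a residue class modulo each prime dividing s. Montgomery's inequality [12] therefore gives

$$\frac{|G_k(\alpha)|^2}{\varphi(s)}\le\sum_{b\bmod s,\ (b,s)=1}|G_k(\alpha+b/s)|^2.$$

The translates $\mathfrak A(R)+b/s$ are pairwise disjoint. To see this, take distinct b/s and b′/s′, and q, q′ ≤ R. Since (qq′,ss′) = 1, the centres a/q + b/s and a′/q′ + b′/s′ are distinct, so they are at least 1/(qq′Z²) apart. The radii of the two arcs have sum at most 16R²/(qq′y), which is smaller.

We also have

$$\sum_s\frac1{\varphi(s)}\ge\frac1{P(R)}\sum_{n\le Z}\frac{\mu^2(n)}{\varphi(n)}\ge\frac{\log Z}{P(R)}.$$

Integrate Montgomery's inequality over $\mathfrak A(R)$ and sum over s. This bounds $\int_{\mathfrak A(R)}|G_k|^2$ by P(R)/log Z times the right side of (6). Finally,

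$$\ell P(R)/\log Z\le2P(R)+2\log R+9.4\le5.6\log R+9.4.\qquad∎$$

Let 𝔐 be the union of the disjoint arcs |α − a/q| ≤ 4000/y with (a,q) = 1 and q ≤ 42. Note that $\mathfrak M\subset\mathfrak A(r_0)$.

### 4.3. Minor arcs

Put $\omega(\alpha)=\min(1,(r_0/h_y(\alpha))^{3/4})$. We claim that for α ∉ 𝔐 and k = 4, 6,

$$|F_k(\alpha)|\le\max\big(0.128\sqrt{\omega(\alpha)},\ 2.28B(4y)\big).\tag{8}$$

Let X = ky and ξ = (α+j)/k. Since k is even, ‖qα‖ ≤ (k/2)‖2qξ‖. Hence $h_y(\alpha)\le h_X(2\xi)$. If $h_X(2\xi)\ge r_0$, Lemma 6(ii) bounds $2|S_X(\xi)|$ by the right side of (8).

Otherwise ω(α) = 1, and ξ = a/q + δ/X with q and δ as in Lemma 6(i). We cannot have both q ≤ 42 and |δ| ≤ 4000, since α = kξ − j would then lie in 𝔐. As φ(q) ≥ 16 for q > 42, we get

$$|S_X(\xi)|\le1/16+10^{-5}<0.064.$$

Now (8) follows from (4).

Since

$$\omega=\int_{r_0}^\infty 1_{\mathfrak A(R)}\cdot\tfrac34r_0^{3/4}R^{-7/4}\,dR,$$

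Lemma 7 gives

$$\int_0^1\omega|G|\le\frac{1.0002\,\big(5.6(\log r_0+4/3)+9.4\big)}{3M}<\frac{28}M.$$

The quantity B(4y)²ℓ decreases with M. At M = 5·10²³ we have B(4y) < 0.017 and ℓ < 57.8. Using (6) and (8),

$$\int_{\alpha\notin\mathfrak M}|F_4F_6G|\le\frac{0.0164\cdot28}M+5.2\,B(4y)^2\,\frac{1.0002\,\ell}{3M}<\frac{0.49}M.\tag{9}$$

### 4.4. Major arcs

Let α = a/q + β ∈ 𝔐. Each $\xi_j$ in (4) has the form a′/q′ + δ/(ky), where q′ divides kq ≤ 252 and δ = yβ. As |δ| ≤ 4000, Lemma 6(i) applies.

The number μ(q′)/φ(q′) is the mean of e(na′/q′) over the units n modulo kq. The sum over j in (4) selects the half of these units with n ≡ 1 (mod k). Thus

$$F_k(a/q+\beta)=\sigma_k(a/q)\,\hat\eta(y\beta)+O^*(3\cdot10^{-5}),$$

where $\sigma_k(a/q)$ is the mean of e(ax/q) over those x modulo q with (kx+1,q) = 1.

If p ∈ {2,3} divides q, then for k = 6 this set of x is invariant under adding q/p. Hence $\sigma_6(a/q)=0$. If (q,6) = 1, then

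$$\sigma_k(a/q)=e(-a\bar k/q)\,\mu(q)/\varphi(q),$$

where $\bar k$ is the inverse of k modulo q.

Replace $F_4F_6$ on 𝔐 by the product of the main terms. By Lemma 7, this changes the integral by at most 10⁻⁴·26/M.

Next extend each β-integral to ℝ. The square-free q ≤ 42 coprime to 6 are 1, 35 and the primes from 5 to 41, and the sum of 1/φ(q) over them is less than 2.3. So the extension changes the integral by at most

$$2.3\cdot1.001\cdot\frac{2}{4000y}<\frac{0.024}{M}.$$

By Fourier inversion, the resulting expression equals

$$J=\sum_{x,x'}\nu_{12}(x)\nu_{24}(x')\,\mathfrak S(M-x-x')\,f(M-x-x').$$

Here f is the density of D = y(Z₁+Z₂), where Z₁ and Z₂ are independent with density η. With $c_q$ denoting the Ramanujan sum,

$$\mathfrak S(n)=\sum_{q\le42,\ (q,6)=1}\frac{\mu^2(q)\,c_q(12n+5)}{\varphi(q)^2}.$$

Since $c_p\ge-1$ for primes p and $c_{35}\ge-6$,

$$\mathfrak S(n)\ge1-\sum_{j\ge2}\frac1{(2j)^2}-\frac1{96}>0.82.$$

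The total variation of f is at most 5/y = 100/M. Integration by parts and (5) give, for 0 ≤ x ≤ M,

$$\sum_{x'}\nu_{24}(x')f(M-x-x')\ge\frac{\mathbb P(D\le M-x)-0.02}{M}.$$

Since 𝔼D < 0.09M, (5) also gives

$$\sum_x\nu_{12}(x)\,\mathbb P(D\le M-x)=\mathbb E\,\nu_{12}([0,M-D])\ge0.9098.$$

Therefore J ≥ 0.82·0.88/M > 0.72/M. After subtracting the two errors, the integral over 𝔐 has real part greater than 0.69/M. Together with (9), this proves (7).

### 4.5. Removing unwanted solutions

The integral I is a weighted count of the solutions of

$$x_4+x_6+x_{12}+x_{24}=M$$

in positive integers for which $4x_4+1$ and $6x_6+1$ are prime powers, and $12x_{12}+1$ and $24x_{24}+1$ are primes. Each weight is at most

$$(25\ell/M)^2\,(\ell/(3M))^2<70\,\ell^4/M^4.$$

By (7), the number of these solutions is at least M³/(350ℓ⁴). For M ≥ 5·10²³ this exceeds 100M^{5/2}.

Fixing one variable leaves at most M² solutions. We discard the following.

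- Solutions in which $4x_4+1$ or $6x_6+1$ is a proper prime power. There are at most 5√M such values of each variable, so at most 10M^{5/2} solutions.
- Solutions in which some $kx_k+1\equiv1\pmod d$. Then d divides $x_k$. Since d > √M, there are at most 4M^{5/2} of these.
- Solutions in which one of the four primes equals 5, or equals p′, or divides p′−1, where p′ is d or another of the four primes. Given p′, there are at most 2ℓ possibilities for that prime. This accounts for at most 32ℓM² < M^{5/2} solutions.

We have discarded at most 15M^{5/2} solutions, so at least one remains. This proves Proposition 5, and with it the Theorem. ∎
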